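\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=30mm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{corollary*}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\vt}{\mathbin{\bar\otimes}}

\title{Horn's Problem in the Hyperfinite Factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

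\begin{document}

\begin{abstract}
We consider Horn's problem for self-adjoint elements of tracial von Neumann algebras. We prove that if such an algebra contains $a_1,\dots,a_n$ with scalar sum, then the hyperfinite $\mathrm{II}_1$ factor $\cR$ contains elements with exactly the same distributions and the same sum. All these solutions are obtained from one fixed $n$-tuple of flags in $\cR$ by minimising a Kempf--Ness functional. As a corollary, the continuous Horn inequalities characterise the distributions of $a$, $b$ and $a+b$ in every $\mathrm{II}_1$ factor. This removes the ultrapower from a theorem of Bercovici and Li, and extends a theorem of Ozawa on sums of projections to arbitrary spectra.
\end{abstract}
\maketitle

Horn's problem asks for the possible eigenvalues of Hermitian matrices $A$, $B$ and $A+B$. By work of Klyachko \cite{Kly} and Knutson--Tao \cite{KT}, they are described by the trace identity and a list of linear inequalities conjectured by Horn; see \cite{Ful} for a survey. The question also makes sense in a $\mathrm{II}_1$ factor, where the list of eigenvalues of a self-adjoint element is replaced by its distribution with respect to the trace. Our main result is that the answer does not depend on the factor: every instance of the problem that has a solution in some tracial von Neumann algebra has an exact solution in the hyperfinite factor $\cR$.

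Bercovici and Li \cite{BL} solved the problem in the ultrapower $\cR^\omega$, in terms of integral versions of Horn's inequalities. Bercovici, Collins, Dykema, Li and Timotin \cite{BCDLT} then showed that these inequalities are necessary in every finite factor. To our knowledge, their sufficiency in $\cR$ has remained open. The case that has received most attention is that of projections with scalar sum. Kruglyak, Rabanovich and Samo\u{\i}lenko \cite{KRS} determined the set $\Sigma_n$ of scalars that are sums of $n$ projections on a Hilbert space, and Shulman \cite[Section 2.5]{Shu} asked which of them occur in $\cR$. For $n\ge5$ the set $\Sigma_n$ contains an interval, and Ozawa \cite[Appendix A]{MR} showed that its interior points do occur.

Let us explain why the matrix theorem does not settle the matter. It provides a sequence of solutions in matrix subalgebras of $\cR$ whose distributions converge to the prescribed ones. This sequence need not have a strongly convergent subsequence, and a weak limit will in general have the wrong distributions. The sequence does define a solution in $\cR^\omega$, but nothing forces that solution to generate a hyperfinite algebra.

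We return instead to the description of matrix solutions by Geometric Invariant Theory \cite{Kly}. There one fixes $n$ flags in general position, regards the eigenvalues as a stability parameter, and finds the matrices by minimising a Kempf--Ness functional \cite{KN}. In a $\mathrm{II}_1$ factor we show that the operators attached to a suitable minimising sequence converge as soon as the functional is bounded below. The real work is therefore to find flags \emph{inside $\cR$} for which this bound holds. We construct a single $n$-tuple of flags that serves for all solvable parameters simultaneously, and obtain the following.

\begin{theorem*}[Exact solutions in the hyperfinite factor, Theorem \ref{thm:main}]
Let $a_1,\dots,a_n$ be self-adjoint elements of a tracial von Neumann algebra with $a_1+\dots+a_n=\gamma 1$, where $\gamma\in\mathbb R$. Then there are self-adjoint $a_1',\dots,a_n'\in\cR$ with $a_1'+\dots+a_n'=\gamma1$ such that $a_i'$ has the same distribution as $a_i$ for every $i$.
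\end{theorem*}

There is no restriction on the spectra, and the given algebra is not assumed to embed into $\cR^\omega$. Since every $\mathrm{II}_1$ factor contains $\cR$, this completes the solution of Horn's problem in this setting.

\begin{corollary*}[Horn's problem in a $\mathrm{II}_1$ factor, Corollary \ref{cor:horn}]
Let $\cM$ be any $\mathrm{II}_1$ factor. Three bounded non-increasing functions on $[0,1)$ are the eigenvalue functions of self-adjoint elements $a$, $b$ and $a+b$ of $\cM$ if and only if they satisfy the trace identity and the continuous Horn inequalities.
\end{corollary*}

The proof of the theorem uses neither the matrix case nor Schubert calculus. In particular, together with \cite{BL} it gives a new proof of the eigenvalue inequalities of \cite{BCDLT}. It also answers Shulman's question for all parameters, including the endpoints of the interval; see Corollary \ref{cor:projections}.

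Several of our tools have well-known predecessors. We certify semistability by a Fuglede--Kadison determinant, which is an analogue of Schofield's semi-invariants \cite{Sch}. The symmetry between its two arguments underlies the reciprocity results of \cite{DW,Bel}. Taking an infimum of a determinant over all scalings is the idea behind Gurvits' capacity \cite{Gur}, which was related to Fuglede--Kadison determinants in \cite{MS}. Regularising determinants by random or free noise goes back at least to \cite{Sni,HS}, and letting the regularisation parameter move with the variance of the noise is reminiscent of \cite{DHK}. What we add is an estimate for a finite random perturbation that is uniform in the stability parameter and in the scaling. This allows the construction to stay inside $\cR$.

\subsubsection*{Global Assumption}
A tracial von Neumann algebra is a von Neumann algebra with a faithful normal tracial state, always denoted by $\tau$. We write $\|x\|_2=\tau(x^*x)^{1/2}$. All inclusions are unital and trace-preserving. The integer $n\geq1$ is fixed throughout.

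\section{Preliminaries on determinants and flags}\label{sec:prelim}

We collect the facts about determinants that we need, and introduce the projections attached to a flag and a stability parameter.

\subsection{Determinants}\label{sec:det}
Let $\cM$ be a tracial von Neumann algebra. We give $M_k(\cM)$ and its corners the unnormalised trace $\Tr(x)=\sum_j\tau(x_{jj})$. Functions of an element of a corner are computed in that corner. For an invertible element $x$ of such a corner, put $\log\Delta(x)=\Tr\log|x|$. By \cite{FK}, the determinant $\Delta$ is multiplicative, and
\begin{equation}\label{eq:series}
\log\Delta(1+x)=\re\sum\nolimits_{k\ge1}(-1)^{k-1}\Tr(x^k)/k\qquad\text{if }\|x\|<1 .
\end{equation}

For $T\ge0$ we have $\tau\log T=\lim_{\delta\downarrow0}\tau\log(T+\delta)\in[-\infty,\infty)$. This quantity is monotone in $T$ and is at most $\log\tau(T)$. For invertible $z$ it satisfies
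\[
\tau\log(zTz^*)=\tau\log T+\tau\log(z^*z).
\]
Finally, suppose that $x=pxq$ for projections $p,q$ of equal trace. Then $xx^*$ and $x^*x$ have the same distribution in their respective corners, since all their moments agree.

\subsection{The action on projections}
Let $p\in\cM$ be a projection and let $z\in\cM$ be invertible. The element $J=zp(pz^*zp)^{-1/2}$ is a partial isometry with $J^*J=p$, and
\[
z\cdot p:=JJ^*=zp(pz^*zp)^{-1}pz^*
\]
is the range projection of $zp$. This defines an action of the invertible elements on the projections that preserves order and trace. We put
\[
\varphi(z,p):=\tau\log(pz^*zp),
\]
where the logarithm is taken in $p\cM p$.

\begin{lemma}\label{lem:phi}
Let $w,z\in\cM$ be invertible, and let $k\in\cM$ be positive and invertible. Then:
\begin{enumerate}
\item $\varphi(wz,p)=\varphi(w,z\cdot p)+\varphi(z,p)$;
\item $\tau(p\log(z^*z))\le\varphi(z,p)\le\tau(p(z^*z-1))$;
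\item $\varphi(k^2,p)-2\varphi(k,p)\ge\frac12\|k^2\cdot p-p\|_2^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
With $V=pz^*zp$ and $J$ as above, we have $pz^*w^*wzp=V^{1/2}(J^*w^*wJ)V^{1/2}$. Hence (1) follows from multiplicativity of the determinant in $p\cM p$.

The first inequality in (2) is Jensen's operator inequality for the operator concave function $\log$. The second follows from $\log t\le t-1$.

For (3), set $p'=k^2\cdot p$. Then $pp'p=(pk^2p)(pk^4p)^{-1}(pk^2p)$, and so
\[
\varphi(k^2,p)-2\varphi(k,p)=-\tau\log(pp'p)\ge\tau(p)-\tau(pp')=\tfrac12\|p'-p\|_2^2 .\qedhere
\]
\end{proof}

\subsection{Flags and transposition}\label{sec:flags}
A \emph{flag} in a tracial von Neumann algebra $\cA$ is an increasing family of projections $q=(q(t))_{t\in[0,1]}$ with $\tau(q(t))=t$. If $z\in\cA$ is invertible, then $z\cdot q:=(z\cdot q(t))_t$ is again a flag.

\begin{definition}[Transposed measure]
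Let $\mu$ be a probability measure on $[0,1]$. Its \emph{transpose} $\mu^\dagger$ is the push-forward of Lebesgue measure on $[0,1]$ under $s\mapsto\mu((s,1])$.
\end{definition}

This is the continuous version of transposing a Young diagram. The function $t\mapsto\mu^\dagger((t,1])$ is the non-increasing quantile function of $\mu$, and hence
\begin{equation}\label{eq:involution}
(\mu^\dagger)^\dagger=\mu .
\end{equation}

Now let $\cN$ be a second tracial von Neumann algebra. We denote by $E_\cN$ and $E_\cA$ the trace-preserving conditional expectations of $\cN\vt\cA$ onto its two tensor factors. Let $b\in\cN$ satisfy $0\le b\le1$ and have distribution $\mu$, and let $q$ be a flag in $\cA$. Identifying $W^*(b)\vt\cA$ with $L^\infty(\mu;\cA)$, we define
\[
\Pi(b,q)\in\cN\vt\cA
\]
to be the projection given by the function $t\mapsto q(t)$. In our applications $\cA$ is always isomorphic to $\cR$.

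\begin{lemma}\label{lem:Pi}
The projection $\Pi=\Pi(b,q)$ has the following properties.
\begin{enumerate}
\item $E_\cN(\Pi)=b$, and $E_\cA(\Pi)$ has distribution $\mu^\dagger$.
\item For invertible $z\in\cA$ we have $z\cdot\Pi=\Pi(b,z\cdot q)$.
\item Let $m\ge1$ and $f_j=q(\frac{j+1}m)-q(\frac jm)$ for $0\le j<m$. For each invertible $x\in\cN$ there are projections $p_j\in\cN$ with
\[
\Bigl\|x\cdot\Pi-\sum\nolimits_jp_j\otimes f_j\Bigr\|_2\le m^{-1/2}.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
The element $E_\cN(\Pi)$ is the function $t\mapsto\tau(q(t))=t$, which is $b$. We have $E_\cA(\Pi)=\int q(t)\,d\mu(t)$, and the $k$-th moment of this element is
\[
\int\min(t_1,\dots,t_k)\,d\mu(t_1)\cdots d\mu(t_k)=\int_0^1\mu((s,1])^k\,ds .
\]
This proves (1). Statement (2) holds because the formula for $z\cdot\Pi$ can be evaluated pointwise in $t$.

For (3), put $r_j=1_{[j/m,\infty)}(b)$. Comparing values at each $t$ shows that
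\[
\sum\nolimits_jr_{j+1}\otimes f_j\le\Pi\le\sum\nolimits_jr_j\otimes f_j ,
\]
and the traces of the two outer projections differ by at most $1/m$. As the action of $x$ preserves order and trace, we may take $p_j=x\cdot r_j$.
\end{proof}

\section{Universal flags}\label{sec:universal}

\subsection{Setup}
By a \emph{partition of unity} we mean a tracial von Neumann algebra $\cN$ together with positive elements $b_1,\dots,b_n\in\cN$ whose sum is $1$. We denote it by $(\cN,b)$. Given flags $q_1,\dots,q_n$ in $\cR$, we obtain projections
\[
P_i:=\Pi(b_i,q_i)\in\cN\vt\cR,\qquad\text{with}\quad\sum\nolimits_i\tau(P_i)=1 .
\]

\begin{definition}[Kempf--Ness functional]
For invertible $z\in\cR$ we set
\[
\kappa_b(z):=\sum\nolimits_i\varphi(z,P_i)-\tau\log(z^*z).
\]
\end{definition}

If $\mu_i$ is the distribution of $b_i$, then $\varphi(z,P_i)=\int\varphi(z,q_i(t))\,d\mu_i(t)$. Thus $\kappa_b$ is the usual Kempf--Ness functional of the flags, where $\mu_i$ gives the weights on the steps of $q_i$. These measures may have atoms, and they may vanish on whole intervals.

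\subsection{The main technical result}
The traces of the $P_i$ add up to one, so the determinant of $\sum_iP_i$ measures how transversal their ranges are. We will show that one choice of flags keeps this determinant away from zero for all $(\cN,b)$.

\begin{proposition}[Existence of universal flags]\label{prop:technical}
There are flags $q_1,\dots,q_n$ in $\cR$ such that for every partition of unity $(\cN,b)$ we have
\[
\tau\log\Bigl(\sum\nolimits_i\Pi(b_i,q_i)\Bigr)\ge-2-\log(n+1).
\]
\end{proposition}

As in finite dimensions, a non-vanishing invariant bounds the Kempf--Ness functional from below.

\begin{corollary}[Lower bound for the Kempf--Ness functional]\label{cor:bounded}
For the flags of Proposition \ref{prop:technical} and every partition of unity $(\cN,b)$, we have
\[
\kappa_b\ge-2-\log(n(n+1)).
\]
\end{corollary}
\begin{proof}
Let $z\in\cR$ be invertible. Set $V_i=P_iz^*zP_i$ and $J_i=zP_iV_i^{-1/2}$. Consider the row $J=(J_1,\dots,J_n)$, the matrix $V=\diag(V_1,\dots,V_n)$, and $X=JV^{1/2}$. Then $XX^*=z(\sum_iP_i)z^*$. Since $\|J\|^2\le n$, we also have $X^*X\le nV$. The projection $\diag(P_1,\dots,P_n)$ has trace one, so Section \ref{sec:det} gives
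\[
\tau\log\Bigl(\sum\nolimits_iP_i\Bigr)+\tau\log(z^*z)=\Tr\log(X^*X)\le\log n+\sum\nolimits_i\varphi(z,P_i).
\]
Now apply Proposition \ref{prop:technical}.
\end{proof}

\section{Proof of the main technical result}\label{sec:proof}

We fix one flag $e$ and look for operators that move it to the desired flags. The plan is to start with the zero operators and a determinant regularised by a constant $\eta=1$. We then repeatedly add a small random perturbation with finitely many outcomes, and use the resulting increase of the determinant to pay for a decrease of $\eta$. The increase is an inner product $\tau(WW')$ of two positive elements of $\cN$, which could be small even when $W$ and $W'$ are not. For this reason we also minimise over a scaling $h\in\cN$. The gradient in $h$ is $W'-W$, so for a nearly optimal scaling the two elements nearly agree.

Sections \ref{sec:regularised} and \ref{sec:averaging} set up the determinant and the perturbation. We estimate a single step in Section \ref{sec:step} and pass to the limit in Section \ref{sec:limit}.

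\subsection{A regularised determinant}\label{sec:regularised}
Let $\cA\cong\cR$, let $e$ be a flag in $\cA$, and let $y=(y_1,\dots,y_n)\in\cA^n$ and $0<\eta\le1$. Given a partition of unity $(\cN,b)$, write $\Pi_i=\Pi(b_i,e)$. We work in the corner of $M_{n+1}(\cN\vt\cA)$ cut out by $\diag(1,\Pi_1,\dots,\Pi_n)$. Its unit has trace $2$, and we write its elements in blocks of sizes $1$ and $n$.

For positive invertible $h\in\cN$ we put
\[
L=(y_1\Pi_1,\dots,y_n\Pi_n),\qquad V_h=\diag(\Pi_1h\Pi_1,\dots,\Pi_nh\Pi_n),
\]
and define
\[
F_b(y,\eta,h):=\log\Delta\begin{pmatrix}\eta h^{-1}&L\\-L^*&\eta V_h\end{pmatrix},
\qquad
\Psi_b(y,\eta):=\inf_hF_b(y,\eta,h).
\]
The matrix is invertible, because its real part is positive and invertible. Neither quantity changes if $\cA$ is replaced by a larger algebra.

\begin{lemma}\label{lem:ends}
We have $\Psi_b(0,1)\ge0$ and $\Psi_b(y,\eta)\le\tau\log(\eta^2+\sum_iy_i\Pi_iy_i^*)$.
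\end{lemma}
\begin{proof}
By Lemmas \ref{lem:phi}(2) and \ref{lem:Pi}(1),
\[
F_b(0,1,h)=\sum\nolimits_i\varphi(h^{1/2},\Pi_i)-\tau\log h\ge\sum\nolimits_i\tau(b_i\log h)-\tau\log h=0 .
\]
For $h=1$, the squared modulus of the matrix defining $F_b$ is $\diag(\eta^2+LL^*,\eta^2+L^*L)$. The two blocks have the same distribution, so $F_b(y,\eta,1)=\tau\log(\eta^2+LL^*)$.
\end{proof}

\subsection{Averaging over a finite group}\label{sec:averaging}
The point of the next lemma is that the group does not depend on $(\cN,b)$ or $x$.

\begin{lemma}\label{lem:averaging}
Given $\cA$, $e$, $y$, $\eta$ as above and $\theta>0$, there is a finite group $\Gamma$ of unitaries in $\cA$ with the following property. For every partition of unity $(\cN,b)$ and every invertible $x\in\cN$, the element
\[
G=\Bigl(1+\eta^{-2}\sum\nolimits_iy_i(x\cdot\Pi_i)y_i^*\Bigr)^{-1}
\]
satisfies
\[
\Bigl\|\frac1{|\Gamma|}\sum_{v\in\Gamma}v^*Gv-E_\cN(G)\Bigr\|_2\le\theta .
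\]
\end{lemma}
\begin{proof}
Choose $m$ with $m^{-1/2}\sum_i\|y_i\|^2\le\eta^2\theta/4$, and let $f_j$ be the increments of $e$ as in Lemma \ref{lem:Pi}(3). Since $\cA$ is the hyperfinite factor, it contains a full matrix algebra $B$ whose conditional expectation $E_B$ satisfies
\[
\sum\nolimits_{i,j}\|y_if_jy_i^*-E_B(y_if_jy_i^*)\|_2\le\eta^2\theta/4 .
\]
Let $\Gamma\subset B$ be the group of signed permutation matrices.

Given $(\cN,b)$ and $x$, let $p_{ij}\in\cN$ be the projections that Lemma \ref{lem:Pi}(3) provides for $x\cdot\Pi_i$. The positive elements
\[
T=\sum\nolimits_iy_i(x\cdot\Pi_i)y_i^*\qquad\text{and}\qquad T_0=\sum\nolimits_{i,j}p_{ij}\otimes E_B(y_if_jy_i^*)
\]
satisfy $\|T-T_0\|_2\le\eta^2\theta/2$. By the resolvent identity, $G_0=(1+\eta^{-2}T_0)^{-1}\in\cN\otimes B$ satisfies $\|G-G_0\|_2\le\theta/2$. By Schur's lemma, averaging over $\Gamma$ agrees with $E_\cN$ on $\cN\otimes B$. Both maps are contractions for $\|\cdot\|_2$, and the claim follows.
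\end{proof}

\subsection{A single step}\label{sec:step}
We now come to the central estimate.

\begin{lemma}\label{lem:step}
There is a constant $c\in(0,\frac12]$, depending only on $n$, with the following property. Let $\cA$, $e$, $y$, $\eta$ be as above, and set $\varepsilon=c\eta^6$. Then there are an integer $N$ and unitaries $u_1,\dots,u_n\in\cA\otimes M_N(\mathbb C)$ with $E_\cA(u_i)=0$ such that
\[
\Psi_b(y+\sqrt\varepsilon\,u,\ \eta-\varepsilon)\ge\Psi_b(y,\eta)-2\varepsilon
\]
for every partition of unity $(\cN,b)$.
\end{lemma}
\begin{proof}
Put $r=\varepsilon/\eta^2=c\eta^4$. All constants implied by $O(\cdot)$ below depend only on $n$, and we take $c$ small in terms of $n$.

Let $\Gamma$ be given by Lemma \ref{lem:averaging} for $\theta=\sqrt r$. Let $\Omega$ be the set of tuples $(v,\zeta_1,\dots,\zeta_n)$, where $v\in\Gamma$ and the $\zeta_i$ are fourth roots of unity, and let $N=|\Omega|$. We define $u_i$ to be the diagonal matrix indexed by $\Omega$ with entries $\zeta_iv$. Then $E_\cA(u_i)=0$, and the trace of any expression in the $u_i$ is an average over $\Omega$.

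Fix $(\cN,b)$ and $h$. It suffices to find $h'$ with
\begin{equation}\label{eq:goal}
F_b(y+\sqrt\varepsilon\,u,\eta-\varepsilon,h)\ge F_b(y,\eta,h')-2\varepsilon .
\end{equation}

\smallskip\noindent\emph{Normalisation.}
We multiply all matrices on both sides by $D^{-1/2}$, where $D=\diag(\eta h^{-1},\eta V_h)$. This does not affect differences of values of $F_b$. Let $J_i=h^{1/2}\Pi_i(\Pi_ih\Pi_i)^{-1/2}$. As $h$ commutes with $y_i$, the matrix defining $F_b(y,\eta,h)$ becomes
\[
M=\begin{pmatrix}1&Y\\-Y^*&1\end{pmatrix},\qquad Y=\eta^{-1}(y_1J_1,\dots,y_nJ_n).
\]
Its inverse is
\[
K=\begin{pmatrix}G&-GY\\G'Y^*&G'\end{pmatrix},\qquad G=(1+YY^*)^{-1},\quad G'=(1+Y^*Y)^{-1}.
\]
We have $\|K\|\le1$, because $M-1$ is skew-adjoint. Hence \eqref{eq:series} shows that for $\|Z\|\le\frac12$,
\begin{equation}\label{eq:taylor}
\log\Delta(M+Z)-\log\Delta(M)=\re\Tr(KZ)-\tfrac12\re\Tr\bigl((KZ)^2\bigr)+O(\|Z\|^3).
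\end{equation}
In particular, the error term does not depend on the size of $y$ or $h$.

Define
\[
A=\sum\nolimits_iJ_iG'_{ii}J_i^*,\qquad W=E_\cN(G),\qquad W'=E_\cN(A).
\]
Then $0\le W\le1$ and $0\le A,W'\le n$. Since $G$ and $G'$ have the same distribution,
\[
w:=\tau(W)=\tau(G)=\Tr(G')=\tau(W').
\]

\smallskip\noindent\emph{Changing the scaling.}
Let $H=(W-W')/4$ and $h'=h^{1/2}\exp(rH)h^{1/2}$. Replacing $h$ by $h'$ changes $M$ by the diagonal matrix $Z$ with entries
\[
\exp(-rH)-1\qquad\text{and}\qquad J_i^*(\exp(rH)-1)J_i\quad(1\le i\le n).
\]
We have $\|Z\|=O(r)$ and $\Tr(KZ)=r\,\tau(H(W'-W))+O(r^2)$. So \eqref{eq:taylor} gives
\begin{equation}\label{eq:scaling}
F_b(y,\eta,h')=F_b(y,\eta,h)-\tfrac r4\|W-W'\|_2^2+O(r^2).
\end{equation}

\smallskip\noindent\emph{Adding the perturbation.}
Replacing $(y,\eta)$ by $(y+\sqrt\varepsilon\,u,\eta-\varepsilon)$ changes $M$ by
\[
Z=-\eta r+\sqrt r\,(S-S^*),\qquad S=\begin{pmatrix}0&U\\0&0\end{pmatrix},\quad U=(u_1J_1,\dots,u_nJ_n).
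\]
Here $\|U\|\le\sqrt n$, so $\|Z\|=O(\sqrt r)$. The functions $\zeta_i$ and $\zeta_i\zeta_j$ have average zero on $\Omega$. Therefore $KS$, $KS^*$, $(KS)^2$ and $(KS^*)^2$ all have trace zero. It follows that
\[
\Tr(KZ)=-2\eta rw,\qquad\Tr\bigl((KZ)^2\bigr)=-2r\,\tau(GUG'U^*)+O(r^{3/2}).
\]
For $i\ne j$ the function $\zeta_i\overline{\zeta_j}$ also has average zero. Moreover, $J_iJ_i^*=h^{1/2}\cdot\Pi_i$, so $G$ is the element of Lemma \ref{lem:averaging} for $x=h^{1/2}$. Thus
\[
\tau(GUG'U^*)=\frac1{|\Gamma|}\sum_{v\in\Gamma}\tau(v^*GvA)\ge\tau(WA)-n\sqrt r=\tau(WW')-n\sqrt r .
\]
Inserting this into \eqref{eq:taylor}, we obtain
\begin{equation}\label{eq:noise}
F_b(y+\sqrt\varepsilon\,u,\eta-\varepsilon,h)\ge F_b(y,\eta,h)+r\bigl(\tau(WW')-2\eta w\bigr)-O(r^{3/2}).
\end{equation}

\smallskip\noindent\emph{Comparison.}
By the Cauchy--Schwarz inequality,
\[
\tau(WW')+\tfrac14\|W-W'\|_2^2=\tfrac14\|W+W'\|_2^2\ge w^2 .
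\]
Subtracting \eqref{eq:scaling} from \eqref{eq:noise} therefore yields a constant $C=C(n)$ with
\begin{align*}
F_b(y+\sqrt\varepsilon\,u,\eta-\varepsilon,h)-F_b(y,\eta,h')&\ge r(w^2-2\eta w)-Cr^{3/2}\\
&\ge-r\eta^2-Cr^{3/2}=-(1+C\sqrt c)\,\varepsilon .
\end{align*}
This implies \eqref{eq:goal} once $C\sqrt c\le1$.
\end{proof}

\subsection{Passing to the limit}\label{sec:limit}
We start with $\cA_0\cong\cR$, a flag $e$ in $\cA_0$, $y^{(0)}=0$ and $\eta_0=1$. Iterating Lemma \ref{lem:step}, we obtain
\[
\cA_{k+1}=\cA_k\otimes M_{N_k}(\mathbb C),\qquad y^{(k+1)}=y^{(k)}+\sqrt{\varepsilon_k}\,u^{(k)},\qquad\eta_{k+1}=\eta_k-\varepsilon_k,
\]
where $\varepsilon_k=c\eta_k^6$. The $\eta_k$ are positive and decrease to $0$, so $\sum_k\varepsilon_k=1$. The tracial completion of $\bigcup_k\cA_k$ is the hyperfinite $\mathrm{II}_1$ factor, and we identify it with $\cR$.

For fixed $i$, the unitaries $u_i^{(k)}$ are pairwise orthogonal in $L^2(\cR)$. Hence $(y_i^{(k)})_k$ is a Cauchy sequence for $\|\cdot\|_2$, and $\|y_i^{(k)}\|_2\le1$. None of these objects depends on a partition of unity, and for every $(\cN,b)$ Lemmas \ref{lem:ends} and \ref{lem:step} give
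\begin{equation}\label{eq:ybound}
\tau\log\Bigl(\eta_k^2+\sum\nolimits_iy_i^{(k)}\Pi_iy_i^{(k)*}\Bigr)\ge-2 .
\end{equation}

The operator norms of the $y_i^{(k)}$ need not be bounded, so we replace these elements by the contractions
\[
g_i^{(k)}=s_ky_i^{(k)},\qquad s_k=\Bigl(1+\sum\nolimits_jy_j^{(k)}y_j^{(k)*}\Bigr)^{-1/2}.
\]
Regarding $y^{(k)}$ and $g^{(k)}$ as rows, we have
\[
\begin{pmatrix}0&g^{(k)}\\g^{(k)*}&0\end{pmatrix}=\psi\begin{pmatrix}0&y^{(k)}\\y^{(k)*}&0\end{pmatrix},\qquad\psi(t)=\frac t{\sqrt{1+t^2}} .
\]
A $1$-Lipschitz function acts on self-adjoint elements as a $1$-Lipschitz map for $\|\cdot\|_2$; this is a standard consequence of \cite[Proposition I.1]{Con}. So $g_i^{(k)}$ converges in $\|\cdot\|_2$ to a contraction $g_i\in\cR$.

Since $s_k^2\le1$, we have
\[
\eta_k^2+\sum\nolimits_ig_i^{(k)}\Pi_ig_i^{(k)*}\ge s_k\Bigl(\eta_k^2+\sum\nolimits_iy_i^{(k)}\Pi_iy_i^{(k)*}\Bigr)s_k .
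\]
Also $\tau\log(s_k^{-2})\le\log\tau(s_k^{-2})\le\log(n+1)$. Together with \eqref{eq:ybound}, this shows that
\[
\tau\log\Bigl(\delta+\sum\nolimits_ig_i^{(k)}\Pi_ig_i^{(k)*}\Bigr)\ge-2-\log(n+1)\qquad\text{whenever }\delta\ge\eta_k^2 .
\]
Letting first $k\to\infty$ and then $\delta\downarrow0$, we arrive at
\begin{equation}\label{eq:gbound}
\tau\log\Bigl(\sum\nolimits_ig_i\Pi_ig_i^*\Bigr)\ge-2-\log(n+1).
\end{equation}

Apply \eqref{eq:gbound} to the partition of unity in $\mathbb C$ with $b_i=1$ and $b_j=0$ for $j\neq i$. This gives $\tau\log(g_ig_i^*)>-\infty$, so $g_i$ has dense range. As $\cR$ is finite, $g_i$ is also injective. The range projections $q_i(t)$ of $g_ie(t)$ therefore form a flag in $\cR$. Since $\|g_i\|\le1$, we have $g_ie(t)g_i^*\le q_i(t)$ for all $t$, and hence
\[
g_i\Pi(b_i,e)g_i^*\le\Pi(b_i,q_i)
\]
for every partition of unity. Proposition \ref{prop:technical} now follows from \eqref{eq:gbound}. \qed

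\section{Construction of exact solutions}\label{sec:exact}

From now on $q_1,\dots,q_n$ denote the flags of Proposition \ref{prop:technical}. Minimising the Kempf--Ness functional of a partition of unity produces a solution of the transposed problem.

\begin{theorem}[Transposed solutions from the universal flags]\label{thm:transpose}
Let $(\cN,b)$ be a partition of unity, and let $\mu_i$ be the distribution of $b_i$. Then there are invertible elements $z_k\in\cR$ such that the limits
\[
a_i=\lim_{k\to\infty}\int z_k\cdot q_i(t)\,d\mu_i(t)
\]
exist in $\cR$ with respect to $\|\cdot\|_2$, the distribution of $a_i$ is $\mu_i^\dagger$, and $\sum_ia_i=1$.
\end{theorem}
\begin{proof}
Write $\kappa=\kappa_b$ and $P_i=\Pi(b_i,q_i)$. By Corollary \ref{cor:bounded}, the infimum $\kappa_0$ of $\kappa$ is finite. Choose invertible $z_k\in\cR$ with $\kappa(z_k)\le\kappa_0+4^{-k}$. Multiplying $z_k$ on the left by a unitary does not change $\kappa(z_k)$. Using polar decompositions, we may thus arrange inductively that $z_{k+1}=x_k^2z_k$ with $x_k$ positive and invertible. Set
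\[
P_i^{(k)}=z_k\cdot P_i,\qquad a_i^{(k)}=E_\cR(P_i^{(k)})=\int z_k\cdot q_i(t)\,d\mu_i(t).
\]
By Lemma \ref{lem:Pi}, each $a_i^{(k)}$ is a positive contraction with distribution $\mu_i^\dagger$. By Lemma \ref{lem:phi}(1), for every invertible $x\in\cR$ we have
\begin{equation}\label{eq:cocycle}
\kappa(xz_k)-\kappa(z_k)=\sum\nolimits_i\varphi(x,P_i^{(k)})-\tau\log(x^*x).
\end{equation}

We first prove convergence. Applying \eqref{eq:cocycle} to $x_k$ and $x_k^2$, and using Lemma \ref{lem:phi}(3), we get
\[
\tfrac12\sum\nolimits_i\|P_i^{(k+1)}-P_i^{(k)}\|_2^2\le\kappa(z_{k+1})+\kappa(z_k)-2\kappa(x_kz_k)\le2\cdot4^{-k}.
\]
Hence $\|a_i^{(k+1)}-a_i^{(k)}\|_2\le2^{1-k}$. The unit ball of $\cR$ is complete for $\|\cdot\|_2$, so the limit $a_i$ exists in $\cR$. Moments are continuous on the unit ball, so $a_i$ has distribution $\mu_i^\dagger$.

It remains to compute the sum. Fix $k$, put $m=\sum_ia_i^{(k)}$, and take $x=\sqrt2\,(1+m)^{-1/2}$ in \eqref{eq:cocycle}. By Lemma \ref{lem:phi}(2) and the inequality $\log t\le t-1$,
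\[
-4^{-k}\le\kappa(xz_k)-\kappa(z_k)\le\tau\Bigl(\frac{2m}{1+m}-m+\log\frac{1+m}2\Bigr)\le-\tau\Bigl(\frac{(m-1)^2}{2(1+m)}\Bigr).
\]
As $0\le m\le n$, this gives $\|m-1\|_2^2\le2(n+1)4^{-k}$. Letting $k\to\infty$ shows that $\sum_ia_i=1$.
\end{proof}

Our main result follows by transposing twice.

\begin{theorem}[Exact solutions in the hyperfinite factor]\label{thm:main}
Let $a_1,\dots,a_n$ be self-adjoint elements of a tracial von Neumann algebra with $\sum_ia_i=\gamma1$, where $\gamma\in\mathbb R$. Then there are self-adjoint $a_1',\dots,a_n'\in\cR$ with $\sum_ia_i'=\gamma1$ such that $a_i'$ has the same distribution as $a_i$ for every $i$. The same holds with any $\mathrm{II}_1$ factor in place of $\cR$.
\end{theorem}
\begin{proof}
Choose $C>\max_i\|a_i\|$. Then $\gamma+nC>0$, and the elements $b_i=(a_i+C)/(\gamma+nC)$ form a partition of unity. Let $\mu_i$ be their distributions.

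Theorem \ref{thm:transpose} gives a partition of unity in $\cR$ with distributions $\mu_i^\dagger$. Applying the theorem again, now to this partition, and using \eqref{eq:involution}, we obtain a partition of unity $b_1',\dots,b_n'$ in $\cR$ with distributions $\mu_i$. The elements $a_i'=(\gamma+nC)b_i'-C$ are as required. The last assertion holds because every $\mathrm{II}_1$ factor contains a copy of $\cR$.
\end{proof}

\begin{remark}[Individual and joint distributions]
Only the individual distributions are preserved. The joint distribution cannot be preserved in general, since the $a_i$ may generate an algebra that is not hyperfinite. We also do not claim that $\kappa_b$ attains its infimum: it is the operators $a_i^{(k)}$ that are shown to converge, and not the $z_k$.
\end{remark}

\section{Horn inequalities and sums of projections}\label{sec:applications}

We finish by deducing the two applications announced in the introduction. The \emph{eigenvalue function} of a self-adjoint element of a tracial von Neumann algebra is the non-increasing function on $[0,1)$ that has the same distribution. We identify functions that agree almost everywhere.

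For $1\le r<N$, let $T_r^N$ be Horn's set of triples $(I,J,K)$ of $r$-element subsets of $\{1,\dots,N\}$, as defined in \cite{Ful}. For such a subset $I$ put $\omega_I=\bigcup_{i\in I}[\frac{i-1}N,\frac iN)$.

\begin{corollary}[Horn's problem in a $\mathrm{II}_1$ factor]\label{cor:horn}
Let $\cM$ be a $\mathrm{II}_1$ factor, and let $u,v,w$ be bounded non-increasing functions on $[0,1)$. The following are equivalent.
\begin{enumerate}
\item There are self-adjoint $a,b\in\cM$ such that $a$, $b$ and $a+b$ have eigenvalue functions $u$, $v$ and $w$.
\item We have $\int_0^1w=\int_0^1u+\int_0^1v$, and
\[
\int_{\omega_K}w\le\int_{\omega_I}u+\int_{\omega_J}v
\]
for all $1\le r<N$ and all $(I,J,K)\in T_r^N$.
\end{enumerate}
\end{corollary}
\begin{proof}
For $\cM=\cR^\omega$ this equivalence is the theorem of Bercovici and Li \cite{BL}. Theorem \ref{thm:main}, applied to the triple $(a,b,-a-b)$, shows that condition (1) does not depend on $\cM$.
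\end{proof}

Following \cite{Shu}, let $\Sigma_n(\cM)$ be the set of $\lambda\in\mathbb R$ such that $\lambda1$ is a sum of $n$ projections in $\cM$.

\begin{corollary}[Scalar sums of projections]\label{cor:projections}
For every $\mathrm{II}_1$ factor $\cM$ we have $\Sigma_n(\cM)=\Sigma_n$.
\end{corollary}
\begin{proof}
The inclusion $\Sigma_n(\cM)\subset\Sigma_n$ is clear. Let $\lambda\in\Sigma_n$. By \cite[Section 2.2]{Shu}, the universal $C^*$-algebra generated by $n$ projections with sum $\lambda1$ has a tracial state. The associated GNS representation yields such projections in a tracial von Neumann algebra. A self-adjoint element with the distribution of a projection is a projection, so Theorem \ref{thm:main} gives $\lambda\in\Sigma_n(\cM)$.
\end{proof}

\begin{remark}[Type I algebras do not suffice]
For $n\ge5$ the set $\Sigma_n$ contains irrational numbers. Taking traces shows that these do not occur in any von Neumann algebra with a summand of finite type I. So $\cR$ cannot be replaced in Theorem \ref{thm:main} by a direct integral of matrix algebras.
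\end{remark}

\end{document}
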